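\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\af}{\mathbb{A}}
\newcommand{\oo}{\mathcal{O}}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Retracts of real rational varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nash conjectured that every closed connected manifold is the real locus of a smooth projective rational variety. This is false in each dimension at least $2$. We prove that it is true up to retracts: every closed connected $n$-manifold is a retract of the real locus of a smooth projective variety of dimension $n+1$ that is rational over $\rr$. The dimension is optimal. It follows that a finite complex is a homotopy retract of the real locus of a smooth projective rational variety exactly when it is connected. As an application, we obtain a rational $7$-fold whose real locus has no totally algebraic model. The proof rests on two results about a prime divisor: dominant blow-Nash maps extend from the divisor to the ambient variety, and every smooth projective model of the divisor lies on a smooth projective model of the ambient variety.
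\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

One of the oldest problems in real algebraic geometry is to decide which manifolds are real loci of algebraic varieties. By the work of Nash~\cite{Nas52} and Tognoli~\cite{Tog73}, all closed smooth manifolds are. Nash also conjectured that the variety can be chosen {\em rational}, i.e., birational over $\rr$ to a projective space, whenever the manifold is connected.

For smooth projective varieties, the conjecture is false. In~\cite{Com14}, Comessatti had already shown that the real locus of a rational surface is never an orientable surface of genus at least $2$. In~\cite{Kol98}, Koll\'ar found strong restrictions on the orientable real loci of rational $3$-folds. Viterbo and Eliashberg excluded hyperbolic manifolds in every dimension at least $3$ (see~\cite[1.7.5]{EGH00}). What is left of the conjecture is the problem of describing the topological types that do occur. We refer to~\cite{Man14} for a survey.

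The general positive results give up algebraicity, smoothness, or projectivity. Every closed connected manifold is obtained from a real projective space by differentiable blow-ups and blow-downs. This is due to Akbulut and King~\cite{AK91} and Benedetti and Marin~\cite{BM92} in dimension $3$, and to Mikhalkin~\cite{Mik97} in general. Every closed connected $3$-manifold is homeomorphic to the real locus of a singular rational variety~\cite{BM92}, and diffeomorphic to that of a rational Moishezon manifold~\cite{Kol02}. Among smooth projective rational varieties, special families display particular phenomena. For instance, real toric varieties can have arbitrary odd torsion~\cite{CP17}, and the real moduli spaces of stable rational curves need not be formal~\cite{EHKR10}. Here we keep smoothness, projectivity, and rationality over $\rr$, and we determine the possible real loci up to retracts.

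\subsection{Closed manifolds}
Our main theorem says that every manifold, including those excluded above, appears as a retract in the next dimension.

\begin{introthm}\label{introthm:manifold}
Let $M$ be a closed connected smooth manifold of dimension $n\geq 1$. There exist a smooth projective rational real variety $X$ of dimension $n+1$ and a smooth divisor $W\subset X$ such that $W(\rr)$ is diffeomorphic to $M$ and $X(\rr)$ retracts smoothly onto $W(\rr)$.
\end{introthm}

By Example~\ref{ex:optimal}, the dimension cannot be lowered for any $n\geq 2$. The point of the theorem is the retraction. Algebraic embeddings of small codimension are provided, for submanifolds of Euclidean space, by recent work of Banecki~\cite{Ban26}. However, an embedding alone does not force the ambient real locus to retain any of the topology of $M$.

We do not control the topology of $X(\rr)\setminus W(\rr)$. In particular, we do not classify the real loci themselves, and we do not prove that the product of $M$ with a sphere is such a real locus (see Question~\ref{quest:product}).

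\subsection{Finite complexes}
A space $L$ is a {\em homotopy retract} of $N$ if there are maps $L\rightarrow N\rightarrow L$ whose composition is homotopic to the identity. The previous theorem leads to the following characterization.

\begin{introthm}\label{introthm:complex}
Let $L$ be a nonempty finite CW complex of dimension $d$. The following are equivalent:
\begin{enumerate}
\item[(i)] $L$ is connected;
\item[(ii)] $L$ is a homotopy retract of $X(\rr)$ for some smooth projective rational real variety $X$;
\item[(iii)] the same holds with $X(\rr)$ parallelizable.
\end{enumerate}
In {\rm (ii)}, one can take $\dim X=2d+2$.
\end{introthm}

Thus, among the homotopy invariant properties that pass to retracts, the real loci of rational varieties share only those that hold for all finite connected complexes. Any homotopy group, cup product, Massey product, or cohomology operation found on a finite connected complex splits off from such a real locus. The torsion and non-formality phenomena mentioned above are special cases.

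\subsection{Algebraic homology}
A class in $H^*(X(\rr);\zz/2)$ is {\em algebraic} if it is Poincar\'e dual to the class of an algebraic subset. Benedetti and Ded\`o~\cite{BD84} and Teichner~\cite{Tei95} constructed manifolds for which every algebraic model carries a non-algebraic class of degree $2$. Having a rational model does not prevent this.

\begin{introthm}\label{introthm:algebraic}
There exists a smooth projective rational real variety $X$ of dimension $7$ with the following property. If $X'$ is a smooth projective real variety and $X'(\rr)$ is homotopy equivalent to $X(\rr)$, then $H^2(X'(\rr);\zz/2)$ contains a non-algebraic class.
\end{introthm}

\subsection{Arbitrary birational classes}
Our method applies to other birational classes as well.

\begin{introthm}\label{introthm:class}
Let $n\geq 1$. Let $Y$ be a smooth projective real variety of dimension $n+1$ with nonempty connected real locus. Then Theorem~\ref{introthm:manifold} holds with ``rational'' replaced by ``birational to $Y$''.
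\end{introthm}

Theorem~\ref{introthm:manifold} and Theorem~\ref{introthm:class} are deduced from the next statement, in which the divisor is prescribed as an algebraic variety.

\begin{introthm}\label{introthm:divisor}
Let $Y$ and $W$ be smooth projective real varieties with nonempty connected real loci. Assume that $W$ is birational to a prime divisor on $Y$. Then $W$ embeds as a divisor in a smooth projective variety $X$ birational to $Y$, in such a way that $X(\rr)$ retracts smoothly onto $W(\rr)$.
\end{introthm}

Every variety is birational to a hypersurface in a projective space. Hence, the previous theorem applies to every $W$ with nonempty connected real locus, and gives a rational $X$.

\subsection{Extension of maps and models of divisors}
The proof of Theorem~\ref{introthm:divisor} has a topological half and an algebraic half. A {\em blow-Nash map} on $Y$ is a Nash map defined on the real locus of some smooth projective variety birational to $Y$. It is {\em dominant} if its image has nonempty interior (see Definition~\ref{def:blow-nash}). The topological half says that there is no obstruction to extending such maps from a divisor.

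\begin{introthm}\label{introthm:extension}
Let $Y$ be a smooth projective real variety and $D\subset Y$ a smooth prime divisor, both with nonempty connected real loci. Let $N$ be a closed connected Nash manifold. Then every dominant blow-Nash map from $D$ to $N$ is the restriction of a blow-Nash map from $Y$ to $N$.
\end{introthm}

For $N=\rr\pp^n$, one extends the homogeneous coordinates. We show that the extension property is unchanged when $N$ is blown up or blown down, and then we apply Mikhalkin's theorem. Since the blow-downs take place in the target of a map, they never have to be realized on a rational variety.

The algebraic half replaces the divisor with the desired model. It holds over any field $k$ of characteristic $0$.

\begin{introthm}\label{introthm:model}
Let $Y$ be a smooth projective variety over $k$ and $D\subset Y$ a prime divisor. Let $f_1,\dots,f_m\in\oo_{Y,D}$ generate the field $k(Y)$. Assume that $f=[1:f_1:\dots:f_m]$ maps $D$ birationally onto a smooth closed subvariety $W\subset\pp^m$. Then there exists a smooth projective variety $X$ birational to $Y$ such that:
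\begin{enumerate}
\item the map $f\colon X\rightarrow\pp^m$ is a morphism, and
\item the birational transform of $D$ on $X$ is a divisor that $f$ maps isomorphically onto $W$.
\end{enumerate}
\end{introthm}

An arbitrary resolution of the image of $f$ would blow up $W$. We avoid this by first rescaling the normal direction of $D$, as in an affine modification~\cite{KZ99}. The required amount of rescaling is finite, by a version of Eisenstein's theorem on the denominators of an algebraic power series.

Section~\ref{sec:prelim} collects the results on real varieties and Nash manifolds that we use. Theorem~\ref{introthm:extension} is proved in Section~\ref{sec:blow-nash} and Theorem~\ref{introthm:model} in Section~\ref{sec:models}. In Section~\ref{sec:retractions}, we combine them to prove the other theorems. Section~\ref{sec:examples} contains examples and open questions.

\section{Preliminaries}\label{sec:prelim}

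Varieties are integral and quasi-projective. The ground field is $\rr$, except in Section~\ref{sec:models}. A {\em model} of a variety $Y$ is a smooth projective variety together with a birational map to $Y$. We use Hironaka's theorems~\cite{Hir64} freely: resolution of singularities and of indeterminacies, by morphisms that are isomorphisms over the locus where the variety is smooth and the map is defined, and embedded resolution.

\subsection{Real varieties}
We begin with some standard facts and an approximation lemma.

Let $Y$ be a smooth projective real variety with $Y(\rr)\neq\emptyset$. Then $Y(\rr)$ is a closed manifold of dimension $\dim Y$. The real points of any nonempty Zariski open subset are dense in $Y(\rr)$ for the Euclidean topology. In particular, a smooth variety with compact real locus has a smooth projective compactification with the same real locus. The number of connected components of $Y(\rr)$ is the same for all models of $Y$~\cite[Theorem 3.4.12]{BCR98}. Hence, smooth projective rational varieties have nonempty connected real loci.

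After a Veronese embedding of degree $2$, the sum of the squares of the homogeneous coordinates becomes a linear form. So there is an embedding $Y\subset\pp^a$ with $Y(\rr)\subset\rr^a$. We write $Y^\circ:=Y\cap\af^a$. A rational function is {\em regular on $Y(\rr)$} if it is defined at every real point.

\begin{lemma}\label{lem:weierstrass}
Let $D\subset Y$ be a smooth prime divisor with $D(\rr)\neq\emptyset$. Let $g\in\rr(D)$ be regular on $D(\rr)$. Let $F\colon Y(\rr)\rightarrow\rr$ be a continuous function that agrees with $g$ on $D(\rr)$. For every $\varepsilon>0$, there exists $x\in\rr(Y)$, regular on $Y(\rr)$, such that $x|_D=g$ and $|x-F|<\varepsilon$ on $Y(\rr)$.
\end{lemma}

\begin{proof}
Let $B$ be the coordinate ring of $Y^\circ$. Let $h\in B$ be the sum of the squares of generators of the ideal of $D$. The real zero set of $h$ is $D(\rr)$. Let $q$ be the sum of the squares of generators of the ideal of denominators of $g$ on $D\cap Y^\circ$. Then $q$ has no zeros on $D(\rr)$, and $p:=qg$ is a regular function on $D\cap Y^\circ$. Lift $p$ and $q$ to $B$. The function
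\[
x_0:=\frac{pq}{q^2+h}
\]
is regular on $Y(\rr)$ and restricts to $g$ on $D$.

By the Weierstrass theorem, there is $b\in B$ with $|F-x_0-b|<\varepsilon/2$ on $Y(\rr)$. For $\eta>0$, set $x:=x_0+bh/(h+\eta)$. Then $x|_D=g$ and
\[
|x-F|<\frac{\varepsilon}{2}+\frac{\eta\,|b|}{h+\eta}.
\]
The compact set $\{|b|\geq\varepsilon/2\}$ is disjoint from $D(\rr)$, so $h$ has a positive lower bound on it. Therefore, the last summand is at most $\varepsilon/2$ on all of $Y(\rr)$ when $\eta$ is small.
\end{proof}

\subsection{Nash manifolds}
A {\em Nash manifold} is a semialgebraic real analytic submanifold of some $\rr^a$. A {\em Nash map} is a real analytic map with semialgebraic graph. We need three classical results about them.

\begin{theorem}\label{thm:nash}
The following statements hold.
\begin{enumerate}
\item Closed Nash manifolds that are diffeomorphic are Nash diffeomorphic.
\item Let $N$ be a closed Nash manifold and $S\subset N$ a Nash submanifold that is the zero set of a Nash function. Then every Nash function on $S$ extends to a Nash function on $N$.
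\item Let $Y$ and $P$ be smooth projective real varieties, with $Y(\rr)$ nonempty and connected. Let $\varphi\colon Y(\rr)\rightarrow P(\rr)$ be a Nash map. The Zariski closure of its graph in $Y\times P$ is irreducible of dimension $\dim Y$. If $V$ is the normalization of this closure, then the graph lifts to a Nash section $\sigma\colon Y(\rr)\rightarrow V(\rr)$ along which $V\rightarrow Y$ is \'etale.
\end{enumerate}
\end{theorem}

The first statement is due to Nash. The second follows from the existence of Nash tubular neighborhoods and Efroymson's extension theorem~\cite{Efr82}. Both can be found in~\cite[Section 8.9]{BCR98}. The third is the construction of Artin and Mazur~\cite{AM65} (see~\cite[Theorem 8.4.4]{BCR98}). At each point, the complexification of the graph is a smooth analytic branch of the Zariski closure, and this branch determines the point of $V$.

\subsection{Blow-ups of manifolds}
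We next recall Mikhalkin's theorem and the algebraic description of a differentiable blow-up.

\begin{theorem}[{\cite{Mik97}}]\label{thm:mikhalkin}
Every closed connected smooth $n$-manifold is diffeomorphic to a manifold obtained from $\rr\pp^n$ by a finite sequence of differentiable blow-ups and blow-downs along closed submanifolds.
\end{theorem}

By treating one component at a time, we may assume that all the centers are connected. Let $N$ be a closed manifold and $Z\subset N$ a closed connected submanifold of positive codimension. By the relative Nash--Tognoli theorem~\cite{AK81}, the pair $(N,Z)$ is diffeomorphic to a pair of nonsingular real algebraic sets. For such an algebraic pair, let $g_0,\dots,g_r$ generate the ideal of $Z$. The differentiable blow-up of $N$ along $Z$ is then the Euclidean closure
\begin{equation}\label{eq:blow-up}
\widetilde{N}=\overline{\{(y,[g_0(y):\dots:g_r(y)])\mid y\in N\setminus Z\}}\subset N\times\rr\pp^r,
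\end{equation}
which is again a nonsingular real algebraic set~\cite[Section 3.5]{BCR98}.

\section{Blow-Nash maps}\label{sec:blow-nash}

The goal of this section is Theorem~\ref{introthm:extension}. Throughout, $Y$ is a smooth projective real variety and $D\subset Y$ is a smooth prime divisor. Both have nonempty connected real loci, and hence so do all their models.

\subsection{Restriction to a divisor}
The following notion is the Nash version, used by Fichou~\cite{Fic05}, of Kuo's blow-analytic maps~\cite{Kuo85}. We only allow algebraic modifications of the source.

\begin{definition}\label{def:blow-nash}
Let $N$ be a Nash manifold. A {\em blow-Nash map} $F\colon Y\rightsquigarrow N$ is a Nash map $Y'(\rr)\rightarrow N$, where $Y'$ is a model of $Y$. We say that $F$ is {\em defined on} $Y'$. Two such maps are identified if they agree on the real points of a common nonempty Zariski open subset. The map is {\em dominant} if its image has nonempty interior.
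\end{definition}

If $F$ is defined on $Y'$, then it is defined on every model that dominates $Y'$. The image does not change, because a birational morphism between models is surjective on real points.

We say that a model $Y'$ is {\em adapted} if $Y'\rightarrow Y$ is a morphism and the strict transform $D'$ of $D$ is smooth. In this case, $D'$ is a model of $D$. Every model of $Y$ is dominated by an adapted one. If $F$ is defined on an adapted model $Y'$, then its restriction to $D'(\rr)$ is a blow-Nash map
\[
F|_D\colon D\rightsquigarrow N.
\]
This does not depend on $Y'$, as any two adapted models are dominated by a third.

\begin{lemma}\label{lem:adapted}
For every model $D_1$ of $D$, there is an adapted model $Y'$ such that $D'\dashrightarrow D_1$ is a morphism.
\end{lemma}

\begin{proof}
Embed $D_1$ in $\pp^a$ and write the map $D\dashrightarrow D_1$ as $[1:g_1:\dots:g_a]$ with $g_i\in\rr(D)$. Lift the $g_i$ to $\oo_{Y,D}$. It suffices to take an adapted model on which the resulting map $Y\dashrightarrow\pp^a$ is a morphism.
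\end{proof}

\subsection{Ratios of Nash functions}
We show that the indeterminacy of a ratio of Nash functions can be removed by an algebraic modification. This is what allows us to stay in the birational class of $Y$.

\begin{lemma}\label{lem:ratio}
Let $g_0,\dots,g_r$ be Nash functions on $Y(\rr)$, not all identically zero. There exist a model $Y'$ with a morphism $p\colon Y'\rightarrow Y$ and a Nash map $h\colon Y'(\rr)\rightarrow\rr\pp^r$ such that
\[
h=[g_0\circ p:\dots:g_r\circ p]
\]
at every point where the right-hand side is defined.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:nash}.(3) to the map $[1:g_0:\dots:g_r]$. We obtain a projective variety $V$, a generically finite morphism $V\rightarrow Y$, and a Nash section $\sigma$. There are rational functions $G_i$ on $V$, regular along the image of $\sigma$, with $G_i\circ\sigma=g_i$. Let $\Gamma\subset V\times\pp^r$ be the closure of the graph of $[G_0:\dots:G_r]$.

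By the flattening theorem~\cite[Premi\`ere partie, Th\'eor\`eme 5.2.2]{RG71}, there is a projective birational morphism $p\colon Y'\rightarrow Y$ such that the strict transform $\Gamma'\subset\Gamma\times_YY'$ is flat over $Y'$. Flatness is preserved by base change, so we may assume that $Y'$ is smooth. The scheme $\Gamma'$ is integral. The morphism $\Gamma'\rightarrow Y'$ is flat, projective, and generically finite. Hence, it is finite, and so is $\Gamma'\rightarrow V\times_YY'$.

Let $V_0\subset V$ be the open subset where $V\rightarrow Y$ is \'etale, and set $V':=V_0\times_YY'$. Then $V'$ is \'etale over $Y'$, and its generic fiber is the spectrum of the field $\rr(V)$. So $V'$ is a smooth variety. Over $V'$, the morphism $\Gamma'\rightarrow V\times_YY'$ is finite and birational, hence an isomorphism. We conclude that $[G_0:\dots:G_r]$ extends to a morphism $V'\rightarrow\pp^r$. We define $h$ to be its composition with the Nash map
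\[
Y'(\rr)\rightarrow V'(\rr),\qquad y\mapsto(\sigma(p(y)),y).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:lift}
Let $\beta\colon\widetilde{N}\rightarrow N$ be the blow-up~\eqref{eq:blow-up} with center $Z$. Let $F\colon Y\rightsquigarrow N$ be a dominant blow-Nash map. There is a unique blow-Nash map $\widetilde{F}\colon Y\rightsquigarrow\widetilde{N}$ with $\beta\circ\widetilde{F}=F$, and it is dominant.
\end{corollary}

\begin{proof}
We may assume that $F$ is defined on $Y$. Since $F$ is dominant, $F^{-1}(Z)$ is a proper analytic subset of the connected manifold $Y(\rr)$. So it is nowhere dense, and the same holds on any higher model. As $\beta$ is bijective over $N\setminus Z$, this gives uniqueness.

Apply Lemma~\ref{lem:ratio} to the functions $g_i\circ F$, with $g_i$ as in~\eqref{eq:blow-up}. The Nash map
\[
\widetilde{F}:=(F\circ p,h)\colon Y'(\rr)\rightarrow N\times\rr\pp^r
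\]
sends a dense subset into the closed set $\widetilde{N}$. Thus, it takes values in $\widetilde{N}$. The image of $F$ contains a nonempty open subset of $N\setminus Z$, so $\widetilde{F}$ is dominant.
\end{proof}

\subsection{The extension theorem}
We can now follow Mikhalkin's sequence one step at a time.

\begin{proof}[Proof of Theorem~\ref{introthm:extension}]
Fix $Y$ and $D$. We say that a closed connected Nash manifold $N$ has {\em property $(E)$} if every dominant blow-Nash map $D\rightsquigarrow N$ is the restriction of a blow-Nash map $Y\rightsquigarrow N$. Such an extension is automatically dominant. By Theorem~\ref{thm:nash}.(1), property $(E)$ only depends on the diffeomorphism type of $N$.\\

\textit{Step 1:} We show that $\rr\pp^n$ has property $(E)$.\\

Let $\varphi\colon D\rightsquigarrow\rr\pp^n$ be dominant. By Lemma~\ref{lem:adapted}, there is an adapted model $Y'$ such that $\varphi$ is defined on $D'$. Let $\xi_0,\dots,\xi_n$ be the homogeneous coordinates, and consider the Nash functions
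\[
\varphi_i:=\frac{\xi_0\xi_i}{\xi_0^2+\dots+\xi_n^2}\circ\varphi
\]
on $D'(\rr)$. By dominance, $\varphi_0$ is not identically zero. Wherever $\varphi_0\neq0$, we have $\varphi=[\varphi_0:\dots:\varphi_n]$. By Theorem~\ref{thm:nash}.(2), each $\varphi_i$ extends to a Nash function $F_i$ on $Y'(\rr)$.

Lemma~\ref{lem:ratio} gives a model $p\colon Y''\rightarrow Y'$ and a Nash map $F\colon Y''(\rr)\rightarrow\rr\pp^n$ that equals $[F_0\circ p:\dots:F_n\circ p]$ wherever $F_0\circ p\neq0$. We may assume that $Y''$ is adapted, with strict transform $D''$. Then $F=\varphi\circ p$ on the dense subset of $D''(\rr)$ where $\varphi_0\circ p\neq 0$. By continuity, $F|_D=\varphi$.\\

\textit{Step 2:} Let $\beta\colon\widetilde{N}\rightarrow N$ be a differentiable blow-up with connected center. We show that $N$ has property $(E)$ if and only if $\widetilde{N}$ does.\\

We may assume that $\beta$ is the algebraic blow-up~\eqref{eq:blow-up}. Suppose that $\widetilde{N}$ has property $(E)$, and let $\varphi\colon D\rightsquigarrow N$ be dominant. By Corollary~\ref{cor:lift}, applied to the variety $D$, it has a dominant lift $\widetilde{\varphi}\colon D\rightsquigarrow\widetilde{N}$. If $\widetilde{F}$ extends $\widetilde{\varphi}$, then $\beta\circ\widetilde{F}$ extends $\varphi$.

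Conversely, suppose that $N$ has property $(E)$, and let $\widetilde{\varphi}\colon D\rightsquigarrow\widetilde{N}$ be dominant. Then $\varphi:=\beta\circ\widetilde{\varphi}$ is dominant, so it has an extension $F\colon Y\rightsquigarrow N$. Let $\widetilde{F}$ be the lift of $F$ given by Corollary~\ref{cor:lift}. Both $\widetilde{F}|_D$ and $\widetilde{\varphi}$ lift $\varphi$. By the uniqueness in Corollary~\ref{cor:lift}, they are equal.\\

By Theorem~\ref{thm:mikhalkin}, the two steps imply that every closed connected Nash manifold has property $(E)$.
\end{proof}

\section{Prescribed models of a divisor}\label{sec:models}

This section is devoted to Theorem~\ref{introthm:model}. The ground field $k$ has characteristic $0$. We write $K:=k(Y)$, $\oo:=\oo_{Y,D}$, and $L:=k(D)$. We fix a uniformizer $t$ of the discrete valuation ring $\oo$. The residue of $y\in\oo$ in $L$ is denoted by $\bar{y}$.

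\subsection{Taylor expansions}
We expand functions in the direction normal to $D$. The bound on the denominators is Eisenstein's theorem, for which we give a direct proof.

\begin{lemma}\label{lem:taylor}
There is an injective homomorphism of $k$-algebras
\[
T\colon\oo\rightarrow L[[t]],\qquad T(y)=\sum_{j\geq0}T_j(y)\,t^j,
\]
with $T(t)=t$ and $T_0(y)=\bar{y}$, that satisfies the following. For every $k$-subalgebra $A\subset L$ with fraction field $L$ and every $y\in\oo$, there exists $0\neq c\in A$ such that $c^jT_j(y)\in A$ for all $j\geq1$.
\end{lemma}

\begin{proof}
The module $\Omega_{\oo/k}$ is free, and $dt$ is part of a basis because $D$ is generically smooth. Hence, there is a $k$-derivation $\partial\colon\oo\rightarrow\oo$ with $\partial t=1$. Set
\[
T_j(y):=\overline{\partial^jy}/j!.
\]
By the Leibniz rule, $T$ is a ring homomorphism. We have $T(t)=t$. Every nonzero ideal of $\oo$ contains a power of $t$, so $T$ is injective.

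Given $y$, choose an affine open subset of $Y$ that meets $D$ and on which both $y$ and $\partial$ are regular. Its coordinate ring $k[b_1,\dots,b_l]\subset\oo$ is stable under $\partial$. We may assume that $b_1=y$. Choose $d\geq0$ such that every $\partial b_i$ is a polynomial of degree at most $d+1$ in $b_1,\dots,b_l$. By induction, $\partial^jy$ is a polynomial in $b_1,\dots,b_l$ of degree at most $1+jd$. For $j\geq1$, this is at most $j(d+1)$. If $0\neq c_0\in A$ is a common denominator of $\bar{b}_1,\dots,\bar{b}_l$, then we can take $c=c_0^{d+1}$.
\end{proof}

From now on, we use $T$ to regard $\oo$ as a subring of $L[[t]]$.

\subsection{Rescaling the normal direction}
We enlarge the list $f_1,\dots,f_m$ by functions that serve as normal coordinates along all of $W$.

\begin{proof}[Proof of Theorem~\ref{introthm:model}]
Set $f_0:=1$ and $n:=\dim W$. We let $\alpha$ run over the indices with $\bar{f}_\alpha\neq0$. For these indices, $f_\alpha$ is a unit of $\oo$. The variety $W$ is covered by the standard affine charts with coordinate rings
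\[
A_\alpha:=k[\bar{f}_0/\bar{f}_\alpha,\dots,\bar{f}_m/\bar{f}_\alpha].
\]
Each $A_\alpha$ is a regular domain with fraction field $L$.\\

\textit{Step 1:} We construct a normal projective variety $X_1$ with function field $K$ that contains $W$.\\

By Lemma~\ref{lem:taylor}, there exists $0\neq c_\alpha\in A_\alpha$ such that $c_\alpha^jT_j(f_i/f_\alpha)\in A_\alpha$ for all $i$ and all $j\geq1$. Write $c_\alpha=G_\alpha(\bar{f}/\bar{f}_\alpha)$, where $G_\alpha$ is a homogeneous polynomial in $m+1$ variables. Let $G:=\prod_\alpha G_\alpha$, and let $\delta$ be its degree. Then
\[
e_\alpha:=G(\bar{f})/\bar{f}_\alpha^{\,\delta}
\]
is a nonzero multiple of $c_\alpha$ in $A_\alpha$. In particular, $G(f)$ is a unit of $\oo$, and
\begin{equation}\label{eq:eisenstein}
f_i/f_\alpha\in A_\alpha[[t/e_\alpha]]\qquad\text{for all $i$ and $\alpha$.}
\end{equation}
Define
\[
z_i:=\frac{t\,f_i^{2\delta+1}}{G(f)^2}\in t\oo,\qquad 0\leq i\leq m.
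\]
Let $X_0\subset\pp^{2m+1}$ be the closure of the image of $Y$ under $[f_0:\dots:f_m:z_0:\dots:z_m]$. Its function field is $K$. Since $\bar{z}_i=0$, the center of $\oo$ on $X_0$ is the copy of $W$ in the linear subspace $\pp^m=\{z=0\}$.

Let $X_1$ be the normalization of $X_0$, and let $W_1$ be the center of $\oo$ on $X_1$. We have $L=k(W)\subset k(W_1)\subset L$. So the finite morphism $W_1\rightarrow W$ is birational. As $W$ is smooth, it is an isomorphism.\\

\textit{Step 2:} We embed the charts of $X_1$ in rings of power series.\\

Fix $\alpha$, and write $A:=A_\alpha$ and $e:=e_\alpha$. Set $s:=t/e^2$, so that $A[[s]]\subset L[[t]]$. As $t/e=es$, it follows from~\eqref{eq:eisenstein} that each $f_i/f_\alpha$ belongs to the subring
\[
A+es\,A[[s]]\subset A[[s]].
\]
Hence, so does $G(f)/f_\alpha^\delta$. Its constant term is $e$. Therefore,
\[
G(f)/f_\alpha^\delta=e(1+sh)\qquad\text{for some $h\in A[[s]]$.}
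\]
We deduce that
\begin{equation}\label{eq:normal}
\frac{z_\alpha}{f_\alpha}=\frac{t}{e^2(1+sh)^2}=\frac{s}{(1+sh)^2}
\qquad\text{and}\qquad
\frac{z_i}{f_\alpha}=\frac{z_\alpha}{f_\alpha}\left(\frac{f_i}{f_\alpha}\right)^{2\delta+1}
\end{equation}
belong to $A[[s]]$. Thus, $A[[s]]$ contains the coordinate ring of the chart $\{f_\alpha\neq0\}$ of $X_0$. The ring $A[[s]]$ is a regular domain, so it is integrally closed. Hence, it also contains the coordinate ring $B$ of the corresponding chart of $X_1$.

The composition $B\rightarrow A[[s]]\rightarrow A$ is the residue map. It is surjective, and its kernel is the ideal of $W_1$. By~\eqref{eq:normal}, the ring $B$ contains an element congruent to $s$ modulo $s^2$. We conclude that
\begin{equation}\label{eq:surjective}
B\rightarrow A[[s]]/(s^2)\quad\text{is surjective.}
\end{equation}

\medskip

\textit{Step 3:} We show that $X_1$ is smooth along $W_1$ and conclude.\\

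Let $w$ be a closed point of $W_1$. It corresponds to a maximal ideal $\mathfrak{m}$ of $A=A_\alpha$ for some $\alpha$. The inclusion $B\subset A[[s]]$ induces a local homomorphism of complete local rings
\[
\widehat{\oo}_{X_1,w}\rightarrow\widehat{A}_{\mathfrak{m}}[[s]].
\]
By~\eqref{eq:surjective}, it is surjective modulo the square of the maximal ideal of the target. Hence, it is surjective. The source has dimension $n+1$. It is a domain, by Zariski's theorem on the analytic normality of normal varieties. The target is regular of dimension $n+1$. So the kernel is zero, and $X_1$ is smooth at $w$.

The map $f\colon X_1\dashrightarrow\pp^m$ is induced by the linear projection that forgets the $z_i$, so it is defined along $W_1$. Resolving the singularities of $X_1$ and the indeterminacy of $f$, we obtain a smooth projective variety $X\rightarrow X_1$ that is isomorphic to $X_1$ near $W_1$. The local ring of $X$ at the generic point of $W_1$ is a discrete valuation ring of $K$ dominated by $\oo$, so it equals $\oo$. Thus, $W_1$ is the birational transform of $D$, and $X$ has the required properties.
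\end{proof}

\section{Retractions of real loci}\label{sec:retractions}

We now put the two previous sections together and prove the remaining theorems of the introduction.

\subsection{Retractions onto a divisor}
We approximate the extension given by Theorem~\ref{introthm:extension} by rational functions, and use these functions as the input of Theorem~\ref{introthm:model}.

\begin{proof}[Proof of Theorem~\ref{introthm:divisor}]
Let $D\subset Y$ be a prime divisor birational to $W$. After an embedded resolution, we may assume that $D$ is smooth. Since $W$ is a model of $D$, the identity of $W(\rr)$ is a dominant blow-Nash map $D\rightsquigarrow W(\rr)$. We apply Theorem~\ref{introthm:extension} and Lemma~\ref{lem:adapted}. After replacing $Y$ with an adapted model, we have a birational morphism $p\colon D\rightarrow W$ and a Nash map
\[
F\colon Y(\rr)\rightarrow W(\rr)\qquad\text{with}\qquad F|_{D(\rr)}=p.
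\]

Choose an embedding $W\subset\pp^a$ with $W(\rr)\subset\rr^a$, and let $w_1,\dots,w_a$ be the affine coordinates. Let $U\subset\rr^a$ be an open tubular neighborhood of $W(\rr)$, with smooth retraction $\rho\colon U\rightarrow W(\rr)$. We apply Lemma~\ref{lem:weierstrass} to each $w_i\circ F$. This gives functions $x_1,\dots,x_a$, regular on $Y(\rr)$, such that
\[
x_i|_D=w_i\circ p\qquad\text{and}\qquad(x_1,\dots,x_a)(Y(\rr))\subset U.
\]
Let $g_1,\dots,g_l$ generate the coordinate ring of $Y^\circ$. Let $t$ be an element of this ring that is a uniformizer of $\oo_{Y,D}$. Set
\[
(f_1,\dots,f_m):=(x_1,\dots,x_a,\,t,\,tg_1,\dots,tg_l).
\]
These functions generate $\rr(Y)$, and they are regular on $Y(\rr)$. They lie in $\oo_{Y,D}$ because $D$ has a real point. Their restrictions to $D$ are $(w_1\circ p,\dots,w_a\circ p,0,\dots,0)$. Hence, $f=[1:f_1:\dots:f_m]$ maps $D$ birationally onto $W\subset\pp^a\subset\pp^m$.

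By Theorem~\ref{introthm:model}, there is a model $X$ of $Y$ on which $f$ is a morphism, together with a divisor that $f$ maps isomorphically onto $W$. We identify this divisor with $W$. The varieties $X$ and $Y$ have a common nonempty Zariski open subset, and its real points are dense in $X(\rr)$. Since $f(Y(\rr))$ is compact, we get
\[
f(X(\rr))\subset f(Y(\rr))\subset U\times\rr^{m-a}.
\]
Let $\operatorname{pr}\colon U\times\rr^{m-a}\rightarrow U$ be the projection. Then
\[
r:=\rho\circ\operatorname{pr}\circ f\colon X(\rr)\rightarrow W(\rr)
\]
is a smooth map that restricts to the identity on $W(\rr)$.
\end{proof}

\subsection{Rational varieties}
Next, we specialize to the birational class of projective space.

\begin{proof}[Proof of Theorem~\ref{introthm:manifold}]
By the Nash--Tognoli theorem and resolution of singularities, there is a smooth projective real variety $W$ with $W(\rr)$ diffeomorphic to $M$. By the primitive element theorem, $W$ is birational to a hypersurface in $\pp^{n+1}$. We conclude by Theorem~\ref{introthm:divisor} with $Y=\pp^{n+1}$.
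\end{proof}

\begin{proof}[Proof of Theorem~\ref{introthm:complex}]
Clearly, (iii) implies (ii). Moreover, (ii) implies (i) because $X(\rr)$ is connected.

Assume (i). We may replace $L$ with a homotopy equivalent simplicial complex of dimension at most $d$, embedded in $\rr^{2d+1}$. Let $P$ be a smooth compact regular neighborhood of $L$, and let $M$ be the double of $P$ along its boundary. Then $M$ is a closed connected manifold of dimension $2d+1$. It retracts onto $P$, and hence onto $L$. Theorem~\ref{introthm:manifold} gives (ii) with $\dim X=2d+2$.

Assume (ii). Choose an affine open subset $X^\circ\subset\af^a$ containing $X(\rr)$, with $a>\dim X$. Let $\mathcal{N}\subset X^\circ\times\af^a$ be the bundle of vectors orthogonal to the tangent spaces for the form $\sum v_i^2$. After removing from $X^\circ$ a closed subset without real points, this form is non-degenerate on $\mathcal{N}$. Consider
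\[
Q:=\left\{(x,v,u)\in\mathcal{N}\times\af^1\ \middle|\ \textstyle\sum v_i^2+u^2=1\right\}.
\]
This is a family of smooth affine quadrics of positive dimension over $X^\circ$, with the section $(v,u)=(0,1)$. Hence, $Q$ is a smooth rational variety, and $Q(\rr)$ retracts onto a copy of $X(\rr)$.

The manifold $Q(\rr)$ is diffeomorphic to the boundary of a tubular neighborhood of $X(\rr)$ in $\rr^{a+1}$. So it is compact, and its tangent bundle becomes trivial after adding a trivial line bundle. Let $\overline{Q}$ be a smooth projective compactification of $Q$. Then $\overline{Q}\times\pp^1$ is rational. Its real locus $Q(\rr)\times S^1$ is parallelizable and has $L$ as a homotopy retract. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{introthm:algebraic}]
We use two known results. First, every algebraic class of degree $2$ on the real locus of a smooth projective variety is the second Stiefel--Whitney class of a topological real vector bundle~\cite{BD84,Tei95}. Second, there exist a closed connected $6$-manifold $M$ and a class $u\in H^2(M;\zz/2)$ that is not the second Stiefel--Whitney class of any real vector bundle~\cite{Tei95}.

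Let $X$ and $r\colon X(\rr)\rightarrow M$ be given by Theorem~\ref{introthm:manifold}. If $r^*u=w_2(\xi)$ for a vector bundle $\xi$ on $X(\rr)$, then $u=w_2(\xi|_M)$, which is impossible. So $r^*u$ is not a second Stiefel--Whitney class. The same is true of its pull-back under a homotopy equivalence $X'(\rr)\rightarrow X(\rr)$. By the first result, this pull-back is not algebraic.
\end{proof}

\subsection{Other birational classes}
To treat an arbitrary $Y$, it remains to find a divisor with a suitable model.

\begin{proof}[Proof of Theorem~\ref{introthm:class}]
After blowing up a real point, we may assume that $Y(\rr)$ has $\rr\pp^{n+1}$ as a connected summand. Collapsing the other summand gives a smooth map $Y(\rr)\rightarrow\rr\pp^{n+1}$ that is a diffeomorphism over some ball in $\rr^{n+1}$. The pull-back of the tautological line bundle is topologically isomorphic to the line bundle of the exceptional divisor, which is algebraic. Hence, the map can be approximated in the $C^\infty$ topology by regular maps~\cite[Theorem 13.3.1]{BCR98}. We obtain a rational map $q\colon Y\dashrightarrow\pp^{n+1}$, defined at all real points, such that $Y(\rr)\rightarrow\rr\pp^{n+1}$ is a diffeomorphism over an open ball $\mathbb{B}\subset\rr^{n+1}$.

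Let $W_0$ be a smooth projective variety with $W_0(\rr)$ diffeomorphic to $M$. A general linear projection $h\colon W_0^\circ\rightarrow\af^{n+1}$ is birational onto its image. After scaling and translating, we may assume that $h(W_0(\rr))\subset\mathbb{B}$. Consider the Nash map
\[
\varphi:=q^{-1}\circ h\colon W_0(\rr)\rightarrow Y(\rr),
\]
and let $\Gamma\subset W_0\times Y$ be the Zariski closure of its graph. We have $q(y)=h(w)$ at every point $(w,y)\in\Gamma$ where both sides are defined. This has two consequences. First, $w$ is a rational function of $y$ on $\Gamma$, so $\Gamma$ is birational to its image in $Y$, which is a prime divisor. Second, $\Gamma(\rr)$ is exactly the graph of $\varphi$.

By Theorem~\ref{thm:nash}.(3), the graph lifts to the smooth locus of the normalization of $\Gamma$. Let $W$ be a resolution of this normalization that is an isomorphism over the smooth locus. The lifted graph is a compact submanifold of $W(\rr)$ diffeomorphic to $M$. It contains all the real points of the open subset where $W\rightarrow\Gamma$ is an isomorphism, so it is dense. Therefore, it is equal to $W(\rr)$. We conclude by Theorem~\ref{introthm:divisor}.
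\end{proof}

\section{Examples and questions}\label{sec:examples}

We end with the limits of the results and with two problems that they leave open. The first example shows that the dimension in Theorem~\ref{introthm:manifold} is optimal.

\begin{example}\label{ex:optimal}
Let $M$ be a closed connected orientable hyperbolic manifold of dimension $n\geq2$. Suppose that $M$ is a submanifold of $X(\rr)$, where $X$ is a smooth projective rational variety of dimension at most $n$. Since $X(\rr)$ is connected, we must have $X(\rr)=M$. This contradicts the theorem of Comessatti~\cite{Com14} if $n=2$, and that of Viterbo and Eliashberg~\cite[1.7.5]{EGH00} if $n\geq3$.
\end{example}

The restrictions of Comessatti and Koll\'ar concern orientable real loci. Orientability can be arranged at the cost of one more dimension.

\begin{example}
Let $X$ be as in Theorem~\ref{introthm:manifold}, and set $X':=\pp(\omega_X\oplus\oo_X)$. This is a smooth projective rational variety of dimension $n+2$. The projection $X'\rightarrow X$ has a section, so $X'(\rr)$ retracts onto $M$. The relative canonical bundle is congruent to the pull-back of $\omega_X$ modulo squares. Hence, $\omega_{X'}$ is the square of a line bundle and $X'(\rr)$ is orientable.
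\end{example}

The retraction is, in general, not algebraic.

\begin{example}
Let $W$ be a smooth projective curve of positive genus whose real locus is a circle. By Theorem~\ref{introthm:divisor}, it lies on a rational surface $X$ such that $X(\rr)$ retracts onto $W(\rr)$. However, every rational map $X\dashrightarrow W$ is constant. This explains why the rational functions in the proof of Theorem~\ref{introthm:divisor} take values in a neighborhood of $W(\rr)$ rather than in $W$.
\end{example}

The strongest stable form of Nash's conjecture would replace the retraction by the projection from a product. Our construction does not give this, since the modifications in Lemma~\ref{lem:ratio} add topology that we cannot remove.

\begin{question}\label{quest:product}
Let $M$ be a closed connected manifold of arbitrary dimension. Is the product of $M$ with suitable spheres the real locus of a smooth projective rational variety?
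\end{question}

A weaker problem is to push the additional topology into high degrees.

\begin{question}
Let $L$ be a finite connected complex and let $m$ be a positive integer. Does there exist a smooth projective rational real variety $X$ with an $m$-connected map $X(\rr)\rightarrow L$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AK81}
S.~Akbulut and H.~King.
\newblock A relative Nash theorem.
\newblock {\em Trans. Amer. Math. Soc.}, 267:465--481, 1981.

\bibitem{AK91}
S.~Akbulut and H.~King.
\newblock Rational structures on $3$-manifolds.
\newblock {\em Pacific J. Math.}, 150:201--214, 1991.

\bibitem{AM65}
M.~Artin and B.~Mazur.
\newblock On periodic points.
\newblock {\em Ann. of Math. (2)}, 81:82--99, 1965.

\bibitem{Ban26}
J.~Banecki.
\newblock Optimal embedding dimension in the Nash--Tognoli theorem, 2026, arXiv:2605.22928.

\bibitem{BD84}
R.~Benedetti and M.~Ded\`o.
\newblock Counterexamples to representing homology classes by real algebraic subvarieties up to homeomorphism.
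\newblock {\em Compositio Math.}, 53:143--151, 1984.

\bibitem{BM92}
R.~Benedetti and A.~Marin.
\newblock D\'echirures de vari\'et\'es de dimension trois et la conjecture de Nash de rationalit\'e en dimension trois.
\newblock {\em Comment. Math. Helv.}, 67:514--545, 1992.

\bibitem{BCR98}
J.~Bochnak, M.~Coste, and M.-F. Roy.
\newblock {\em Real algebraic geometry}.
\newblock Ergeb. Math. Grenzgeb. (3), vol.~36. Springer, Berlin, 1998.

\bibitem{CP17}
S.~Choi and H.~Park.
\newblock On the cohomology and their torsion of real toric objects.
\newblock {\em Forum Math.}, 29:543--553, 2017.

\bibitem{Com14}
A.~Comessatti.
\newblock Sulla connessione delle superficie razionali reali.
\newblock {\em Ann. Mat. Pura Appl.}, 23:215--283, 1914.

\bibitem{Efr82}
G.~Efroymson.
\newblock The extension theorem for Nash functions.
\newblock In {\em G\'eom\'etrie alg\'ebrique r\'eelle et formes quadratiques}, Lecture Notes in Math., vol.~959, pages 343--357. Springer, Berlin, 1982.

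\bibitem{EGH00}
Y.~Eliashberg, A.~Givental, and H.~Hofer.
\newblock Introduction to symplectic field theory.
\newblock {\em Geom. Funct. Anal.}, Special Volume, Part II:560--673, 2000.

\bibitem{EHKR10}
P.~Etingof, A.~Henriques, J.~Kamnitzer, and E.~Rains.
\newblock The cohomology ring of the real locus of the moduli space of stable curves of genus $0$ with marked points.
\newblock {\em Ann. of Math. (2)}, 171:731--777, 2010.

\bibitem{Fic05}
G.~Fichou.
\newblock Motivic invariants of arc-symmetric sets and blow-Nash equivalence.
\newblock {\em Compos. Math.}, 141:655--688, 2005.

\bibitem{Hir64}
H.~Hironaka.
\newblock Resolution of singularities of an algebraic variety over a field of characteristic zero. I, II.
\newblock {\em Ann. of Math. (2)}, 79:109--326, 1964.

\bibitem{KZ99}
S.~Kaliman and M.~Zaidenberg.
\newblock Affine modifications and affine hypersurfaces with a very transitive automorphism group.
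\newblock {\em Transform. Groups}, 4:53--95, 1999.

\bibitem{Kol98}
J.~Koll\'ar.
\newblock The Nash conjecture for threefolds.
\newblock {\em Electron. Res. Announc. Amer. Math. Soc.}, 4:63--73, 1998.

\bibitem{Kol02}
J.~Koll\'ar.
\newblock The Nash conjecture for nonprojective threefolds.
\newblock In {\em Symposium in Honor of C. H. Clemens}, Contemp. Math., vol.~312, pages 137--152. Amer. Math. Soc., 2002.

\bibitem{Kuo85}
T.-C. Kuo.
\newblock On classification of real singularities.
\newblock {\em Invent. Math.}, 82:257--262, 1985.

\bibitem{Man14}
F.~Mangolte.
\newblock Topologie des vari\'et\'es alg\'ebriques r\'eelles de dimension $3$, 2013, arXiv:1306.0234.

\bibitem{Mik97}
G.~Mikhalkin.
\newblock Blowup equivalence of smooth closed manifolds.
\newblock {\em Topology}, 36:287--299, 1997.

\bibitem{Nas52}
J.~Nash.
\newblock Real algebraic manifolds.
\newblock {\em Ann. of Math. (2)}, 56:405--421, 1952.

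\bibitem{RG71}
M.~Raynaud and L.~Gruson.
\newblock Crit\`eres de platitude et de projectivit\'e.
\newblock {\em Invent. Math.}, 13:1--89, 1971.

\bibitem{Tei95}
P.~Teichner.
\newblock $6$-dimensional manifolds without totally algebraic homology.
\newblock {\em Proc. Amer. Math. Soc.}, 123:2909--2914, 1995.

\bibitem{Tog73}
A.~Tognoli.
\newblock Su una congettura di Nash.
\newblock {\em Ann. Scuola Norm. Sup. Pisa (3)}, 27:167--185, 1973.

\end{thebibliography}

\end{document}
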